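# Does approximate geometry determine a C\*-algebra? Stability of Kadison's isometry theorem and the separable Kadison–Kastler problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every almost isometry from a simple unital C\*-algebra onto a C\*-algebra is close to an isometry, with a universal modulus. Separable nuclear C\*-algebras are also stable for the ordinary Banach–Mazur distance. Stability fails for a separable exact algebra with one nontrivial ideal, and the same example shows that close separable C\*-algebras need not be isomorphic. We also construct continuum many nonisomorphic simple separable exact C\*-algebras, any two of which have arbitrarily close representations.

## 1. Introduction

Prompted by a question of Blecher, Akemann and Weaver [AW] showed how to recognize the unitaries, partial isometries and invertible elements of a C\*-algebra from its Banach space geometry. Behind their work is Kadison's theorem [K]: a surjective linear isometry between unital C\*-algebras is a Jordan \*-isomorphism multiplied by a unitary. We ask whether the algebra is still determined when its geometry is known only approximately.

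An *ε-isometry* is a complex-linear bijection $T$ with $\|T\|,\|T^{-1}\|\le1+\varepsilon$. The Banach–Mazur distance $d_{BM}$ is the infimum of $\|T\|\|T^{-1}\|$ over linear isomorphisms, and $d_{cb}$ is its completely bounded version. For algebras on one Hilbert space, the Kadison–Kastler distance $d_{KK}$ [KK] is the Hausdorff distance between their unit balls.

### Previous results

* Commutative C\*-algebras with $d_{BM}<2$ are isomorphic (Amir [Am], Cambern [Ca]).
* Von Neumann algebras and separable nuclear C\*-algebras are stable for $d_{cb}$ (Ricard–Roydor [RR]). Roydor [Ro] proved $d_{BM}$-stability of von Neumann algebras under hypotheses of vanishing cohomology; for that vanishing see [O4].
* If $A$ is separable and nuclear and $d_{KK}(A,B)<1/420000$, then $A\cong B$ [CSSWW, Theorem 4.3]. Close von Neumann algebras are conjugate by a unitary near $1$ [O2].
* Choi and Christensen [CC] found close nonisomorphic C\*-algebras. These, and the $d_{cb}$ counterexamples derived from them in [RR], are nonseparable.
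* Close separable C\*-algebras need not be unitarily conjugate [O3]. That paper explicitly makes no assertion of nonisomorphism. The question whether close, or approximately isomorphic, separable unital C\*-algebras must be isomorphic is recorded in [AFT, §7].

### New results

**Theorem A.** For every $\eta>0$ there is $\varepsilon>0$ with the following property. If $A$ is a simple unital C\*-algebra, $B$ is any C\*-algebra, and $T:A\to B$ is an ε-isometry, then there is a surjective linear isometry $U:A\to B$ with $\|T-U\|\le\eta$. In particular, for a universal $\varepsilon_0>0$, the inequality $d_{BM}(A,B)<1+\varepsilon_0$ implies $B\cong A$ or $B\cong A^{op}$.

No separability, nuclearity or complete boundedness is assumed.

**Theorem B.** There is a universal $\varepsilon_1>0$ such that, if $A$ is a separable nuclear C\*-algebra and $B$ is a C\*-algebra with $d_{BM}(A,B)<1+\varepsilon_1$, then $A$ and $B$ are Jordan \*-isomorphic.

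**Theorem C.** There are separable unital exact C\*-algebras $E_t$, $0\le t\le 3/4$, on one separable Hilbert space, each with exactly one nontrivial closed ideal, such that:

1. there are unital \*-preserving linear bijections $T_t:E_0\to E_t$ with $\|T_t-\mathrm{id}\|_{cb}=O(t)$ and $\|T_t^{-1}-\mathrm{id}\|_{cb}=O(t)$;
2. for $t>0$, $E_t$ is not linearly isometric, hence not isomorphic, to $E_0$.

Thus $d_{KK}(E_0,E_t)\to0$ and $d_{cb}(E_0,E_t)\to1$. This answers the separable Kadison–Kastler isomorphism problem negatively. It also shows that Theorem A fails with one nontrivial ideal, and that "nuclear" cannot be replaced by "exact" in Theorem B.

**Theorem D.**

1. There are continuum many pairwise nonisometric separable unital exact C\*-algebras with mutual distance $d_{cb}=1$.
2. There are continuum many pairwise nonisometric separable unital exact *simple* purely infinite C\*-algebras, any two of which have faithful unital representations on a separable Hilbert space with $d_{KK}$ arbitrarily small.

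So simple unital algebras are stable for $d_{BM}$ but not for $d_{KK}$.

Theorem A uses one recent result, from OpenAI's preprint solving Kadison's similarity problem.

**Commutator estimate** [O1]. There is an absolute constant $k$ such that, for every von Neumann algebra $N\subset B(K)$ and every $s\in B(K)$, the cb-norm of the map $y\mapsto sy-ys$ on $N$ is at most $k$ times its norm.

We apply it only to weak closures of representations of hereditary subalgebras of $A$ or $A^{op}$. For nuclear or purely infinite $A$ that case is classical (see [Ch]). Theorems B, C and D do not use it.

**Notation.** Constants in $O(\cdot)$ are universal, and $\delta,\gamma$ are assumed sufficiently small. We write $A\subset_\gamma B$ if $\operatorname{dist}(x,B)\le\gamma\|x\|$ for all $x\in A$. Inner products are linear in the first variable.

## 2. Almost isometries in irreducible representations

We begin with an ultraproduct argument of the kind used in [RR]. Representations of $B$ are extended normally to $B^{**}$.

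**Lemma 2.1.** For each $\delta>0$ there is $\varepsilon\in(0,\delta)$ such that the following holds for every ε-isometry $T:A\to B$ between nonzero C\*-algebras. The element $T^{**}(1)$ is invertible. Let $w$ be its unitary polar part, and put $S=w^*T^{**}$. Then:

(a) For contractions $x,y\in A^{**}$, the elements $S(1)-1$, $S(x^*)-S(x)^*$ and $S(xyx)-S(x)S(y)S(x)$ have norm at most $\delta$.

(b) Let $\pi$ be an irreducible representation of $B$, and put $\Phi=\pi S$. Either $\|\Phi(xy)-\Phi(x)\Phi(y)\|\le\delta$ for all contractions $x,y\in A^{**}$, or $\|\Phi(xy)-\Phi(y)\Phi(x)\|\le\delta$ for all of them.

(c) $S(A)\subset_\delta B$ and $B\subset_\delta S(A)$.

If $A$ is unital, then $B$ is unital, $w\in B$ and $S(A)=B$.

*Proof.* Suppose one assertion fails for a sequence of $1/n$-isometries $T_n:A_n\to B_n$. The ultraproduct $\mathbf T:\prod_\omega A_n^{**}\to\prod_\omega B_n^{**}$ is a surjective isometry. By Kadison's theorem, $\mathbf T=\mathbf wJ$, where $\mathbf w=\mathbf T(1)$ is unitary and $J$ is a Jordan \*-isomorphism. Hence $T_n^{**}(1)$ is invertible for ω-almost all $n$, $\mathbf w=(w_n)$, and $J=(S_n)$. So (a) holds for ω-almost all $n$.

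For irreducible representations $\pi_n$, the map $(\pi_nS_n)$ is a Jordan homomorphism onto $\prod_\omega B(H_n)$. This algebra is prime, because $\sup_{\|x\|\le1}\|axb\|=\|a\|\|b\|$ in each $B(H_n)$. By Herstein's theorem [He], a Jordan homomorphism onto a prime complex algebra is multiplicative or antimultiplicative. This gives (b) for ω-almost all $n$.

Put $\mathbf A=\prod_\omega A_n$, $\mathbf B=\prod_\omega B_n$ and $R=J(\mathbf A)=\mathbf w^*\mathbf B$. For self-adjoint $a\in\mathbf A$ we have $J(a^2)=\mathbf T(a)^*\mathbf T(a)\in\mathbf B$, so $R\subset\mathbf B$. Thus $R$ is a closed self-adjoint right ideal of $\mathbf B$, hence an ideal. It contains every $b^*b=(\mathbf w^*b)^*(\mathbf w^*b)$, so $R=\mathbf B$. This gives (c) for ω-almost all $n$, and we have a contradiction in every case.

If $A$ is unital, then $T(1)\in B$ is invertible in $B^{**}$. Functional calculus gives $1,w\in B$. ∎

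**Proposition 2.2.** In this situation, for every irreducible $\pi:B\to B(H)$ there is an irreducible representation $\theta_\pi$ of $A$ or $A^{op}$ on $H$ with $\|\pi S|_A-\theta_\pi\|=O(\delta)$.

*Proof.* Replacing $A$ by $A^{op}$ if necessary, assume the first alternative in (b). Fix a unit vector $\xi\in H$, and let $p\in B^{**}$ be the support of its pure state. Then $pB^{**}p=\mathbb Cp$ and $\pi(p)\xi=\xi$.

By (a), $S^{-1}(p)$ is self-adjoint and idempotent up to $O(\delta)$. So there is a nonzero projection $q\in A^{**}$ with $\|S(q)-p\|=O(\delta)$. For a contraction $y=qyq$, (a) shows that $S(y)$ is within $O(\delta)$ of $pS(y)p\in\mathbb Cp$. Hence $y$ is within $O(\delta)$ of $\mathbb Cq$. A nontrivial subprojection of $q$ has distance $1/2$ from $\mathbb Cq$, so $qA^{**}q=\mathbb Cq$.

Therefore $A^{**}q$ is a Hilbert space, with $\langle y,z\rangle q=z^*y$, on which $A$ acts irreducibly by left multiplication. Define $W:A^{**}q\to H$ by $Wy=\Phi(y)\xi$. Then
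$$\|Wy\|^2=\langle\Phi(y^*y)\xi,\xi\rangle+O(\delta)\|y\|^2=(1+O(\delta))\|y\|^2 .$$
Every unit vector of $H$ equals $\pi(b)\xi$ for a contraction $b\in B^{**}$, and so lies within $O(\delta)$ of $W(S^{-1}(b)q)$. Thus $W$ is bijective and within $O(\delta)$ of a unitary. Finally, $\|W(xy)-\Phi(x)Wy\|\le\delta\|x\|\|y\|$. Transport left multiplication to $H$ by that unitary. ∎

## 3. Proof of Theorem B

After rescaling we have an ε-isometry $T:A\to B$. Let $\pi$ be the direct sum of a separating family of irreducible representations of $B$. The sum of the maps from Proposition 2.2 is $\theta=\theta_+\oplus\theta_-$, with $\theta_+$ multiplicative and $\theta_-$ antimultiplicative.

Since $\|\pi S(x)\|=\|Tx\|$ for $x\in A$, we have $\|\theta(x)\|\ge(1-O(\delta))\|x\|$. So $\theta$ is injective with closed range. By Lemma 2.1(c), $\theta(A)\subset_{O(\delta)}\pi(B)\subset_{O(\delta)}\theta(A)$.

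We claim that $\theta(A)$ is an algebra. Put $I_\pm=\ker\theta_\pm$, and let $x,y\in A$ be contractions. Because $\pi(B)$ is an algebra, $\theta(x)\theta(y)$ is within $O(\delta)$ of some $\theta(z)$. Thus $xy-z$ has norm $O(\delta)$ modulo $I_+$, and $yx-z$ has norm $O(\delta)$ modulo $I_-$. So commutators of contractions in $A/(I_++I_-)$ have norm $O(\delta)$.

A noncommutative C\*-algebra contains a norm-one element $x$ with $x^2=0$, and then $\|[x,x^*]\|=1$. Hence $A/(I_++I_-)$ is commutative. Writing $xy-yx=i_++i_-$ with $i_\pm\in I_\pm$, we get $\theta(x)\theta(y)=\theta(xy-i_+)$. This proves the claim.

The C\*-algebra $\theta(A)$ has the ideal $\theta(I_+)\cong I_+^{op}$, with quotient $A/I_+$. It is therefore separable and nuclear. By the theorem of [CSSWW] quoted above, $\theta(A)\cong B$. Since $\theta$ is a Jordan \*-isomorphism onto its range, the proof is complete. ∎

## 4. Proof of Theorem A

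We show that a linear perturbation of size γ is spatial up to $O(\gamma^2)$ on a small hereditary subalgebra. The maximality argument that finds this subalgebra is analogous to James's proof that $c_0$ is not distortable [Ja]. Simplicity then spreads the improvement to the whole algebra, and we iterate.

If $D$ is a nonzero hereditary subalgebra of an irreducible algebra $A\subset B(H)$, then $D$ acts irreducibly on $H_D=\overline{DH}$. By Kadison transitivity, each vector of $H_D$ is fixed by a positive contraction in $D$.

**Lemma 4.1.** Let $A\subset B(H)$ be unital and irreducible, $D\subset A$ hereditary, $\xi\in H_D$ a unit vector, $a=a^*\in A$ and $\eta>0$. There is a hereditary $D'\subset D$ with $\xi\in H_{D'}$ such that $|\langle a\zeta,\zeta\rangle-\langle a\xi,\xi\rangle|\le\eta$ for all unit $\zeta\in H_{D'}$.

*Proof.* Subtract a scalar so that $\langle a\xi,\xi\rangle=0$. Choose a positive contraction $d\in D$ fixing $\xi$. Excision of pure states [AAP, Proposition 2.2] gives a positive contraction $e\in D$ fixing $\xi$ with $\|edade\|<\eta/2$. Then $r=de^2d$ fixes $\xi$, and $\|rar\|<\eta/2$. Let $D'$ be the hereditary subalgebra generated by $(r-(1-\eta'))_+$, where $0<\eta'<1$ and $4\eta'\|a\|\le\eta$. The conclusion follows from $\|\zeta-r\zeta\|\le\eta'\|\zeta\|$ on $H_{D'}$. ∎

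The next lemma adapts an argument of Christensen [Ch]. The operator $V$ acts diagonally on matrices.

**Lemma 4.2.** Let $D,B\subset B(H)$ be C\*-algebras with $1\in B$, and let $\|V-1\|\le1/2$. Suppose $\operatorname{dist}(VyV^*,B)\le\eta\|y\|$ for all $y\in D$. Then $\operatorname{dist}(VYV^*,M_n(B))=O(\eta)\|Y\|$ for all $n$ and all $Y\in M_n(D)$.

*Proof.* Put $X=VYV^*$. By Hahn–Banach, the distance is the value at $X$ of a functional $\langle\sigma_n(\cdot)\alpha,\beta\rangle$ that annihilates $M_n(B)$. Here $\sigma$ is a unital, possibly nonnormal, representation of $B(H)$, and $\|\alpha\|,\|\beta\|\le1$. We suppress $\sigma$.

The projection onto $\overline{M_n(B)\alpha}$ has the form $1_n\otimes m$ with $m\in B'$. It fixes $\alpha$ and kills $\beta$. So the distance is at most $\|[1_n\otimes m,X]\|$.

Put $s=V^{-1}mV$ and $s'=V^*m(V^*)^{-1}$. Then $[m,VyV^*]=V(sy-ys')V^*$, so $\|sy-ys'\|\le8\eta\|y\|$ on $D$. By Kaplansky density this holds on the weak closure $N$ of $D$. If $P$ is the unit of $N$, then $r=sP-Ps'$ has norm at most $8\eta$, and
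$$sy-ys'=[PsP,y]+(1-P)ry+yr\qquad(y\in N).$$
Hence $y\mapsto[PsP,y]$ has norm at most $24\eta$. By the commutator estimate, $y\mapsto sy-ys'$ has cb-norm at most $(24k+16)\eta$. ∎

Let $A,B\subset B(H)$ be unital and irreducible, with $A$ simple and $\dim H=\infty$. Then $A$ contains no nonzero compact operator, so $H_D$ is infinite-dimensional for every nonzero hereditary $D\subset A$. Say that $(A,B)$ has **property $P(\gamma)$** if:

* $A\subset_\gamma B$ and $B\subset_\gamma A$;
* there are a nonzero hereditary $D\subset A$ and a \*-preserving linear map $T:D\to B$ with $\|T-\mathrm{id}_D\|\le\gamma$.

**Proposition 4.3.** If $(A,B)$ has $P(\gamma)$, there is a unitary $u$ with $\|u-1\|=O(\gamma)$ such that $(uAu^*,B)$ has $P(O(\gamma^2))$.

*Proof.* Put $L=T-\mathrm{id}_D$. We construct nonzero hereditary subalgebras $D\supset D_0\supset\dots\supset D_4$, and write $H_j=H_{D_j}$.

**Step 1: a maximality argument.** We find $D_1$ such that
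$$|\langle L(y)\zeta,\zeta\rangle|=O(\gamma^2)\|y\|\|\zeta\|^2\quad\text{whenever } y=y^*\in D_1,\ \zeta\in H_1,\ y\zeta=0. \tag{1}$$

Let $\mu$ be the supremum of $\langle L(x)\xi,\xi\rangle$ over self-adjoint contractions $x\in D$ and unit vectors $\xi\in H_D$ with $x\xi=0$. Choose such a pair $(x_0,\xi)$ with value greater than $\mu-\gamma^2$. Put $x=f(x_0)$, where $f:[-1,1]\to[-1,1]$ is continuous, vanishes near $0$, and is so close to the identity that
$$c:=\langle L(x)\xi,\xi\rangle>\mu-\gamma^2 .$$
Let $D_0=\{y\in D:xy=yx=0\}$. Then $\xi\in H_0$. Indeed, take a real continuous $g$ with $g(0)=1$ and $fg=0$, and take $d\in D$ fixing $\xi$. Then $g(x_0)dg(x_0)$ lies in $D_0$ and fixes $\xi$.

We have $\langle T(x)\xi,\xi\rangle=c$. Lemma 4.1, applied in $B$, and transitivity give a positive contraction $b\in B$ with $b\xi=\xi$ and
$$\big|\langle T(x)b\zeta,b\zeta\rangle-c\|b\zeta\|^2\big|\le\gamma^2\|\zeta\|^2\qquad(\zeta\in H).$$
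Choose $a\in A$ with $\|a-(1-b)\|\le2\gamma$, so that $\|a\xi\|\le2\gamma$. Lemma 4.1, applied to $a^*a$, gives $D_1\subset D_0$ with $\|a\zeta\|\le3\gamma$ for unit $\zeta\in H_1$.

For these vectors, $\|\zeta-b\zeta\|\le5\gamma$ and $x\zeta=0$. Thus $\langle xb\zeta,b\zeta\rangle=\langle x(b\zeta-\zeta),b\zeta-\zeta\rangle=O(\gamma^2)$. Using $\|L\|\le\gamma$ and $|c|\le\gamma$, we obtain
$$\langle L(x)\zeta,\zeta\rangle=\langle L(x)b\zeta,b\zeta\rangle+O(\gamma^2)=\langle T(x)b\zeta,b\zeta\rangle+O(\gamma^2)=c+O(\gamma^2).$$

Now let $y\in D_1$ be a self-adjoint contraction with $y\zeta=0$. Since $xy=0$, both $x\pm y$ are self-adjoint contractions killing $\zeta$. Therefore
$$c+O(\gamma^2)\pm\langle L(y)\zeta,\zeta\rangle\le\mu<c+\gamma^2,$$
which proves (1).

**Step 2: $L$ is locally almost spatial.** The algebra $D_1^{**}$ has $B(H_1)$ as a direct summand. For $\alpha,\beta\in H_1$, let $e_{\alpha,\beta}=\langle\cdot,\beta\rangle\alpha$, regarded as an element of this summand. Extend $L$ weak\*-continuously to a map $D_1^{**}\to B(H)$.

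For unit $\zeta\in H_1$, the algebra $\{y\in D_1:y\zeta=y^*\zeta=0\}$ is weak\*-dense in $(1-e_{\zeta,\zeta})D_1^{**}(1-e_{\zeta,\zeta})$, because the support of a pure state is a closed projection [Pe, 3.13.6]. By Kaplansky density, (1) holds for self-adjoint $y\in D_1^{**}$ as well.

Fix a unit vector $\xi_0\in H_1$, and put $p_0=e_{\xi_0,\xi_0}$. Let $D_2=\{y\in D_1:y\xi_0=y^*\xi_0=0\}$. It is nonzero by transitivity, and $H_2\perp\xi_0$. Define
$$h_0\alpha=L(e_{\alpha,\xi_0})\xi_0\quad(\alpha\in H_1),\qquad h_0|_{H_1^\perp}=0,\qquad h=h_0-\tfrac12\langle L(p_0)\xi_0,\xi_0\rangle1 .$$
Then $\|h\|\le2\gamma$.

Take a self-adjoint contraction $y\in D_2$ and a unit vector $\zeta\in H_2$, and put $r=\langle y\zeta,\zeta\rangle$. For $|z|=1$, the self-adjoint element
$$Y_z=y-\bar z\,e_{y\zeta,\xi_0}-z\,e_{\xi_0,y\zeta}+rp_0$$
has norm at most $4$ and kills $\zeta+z\xi_0$. Apply (1) to this pair and average over $z$. This gives
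$$\langle(L(y)-hy-yh^*)\zeta,\zeta\rangle+\langle L(y)\xi_0,\xi_0\rangle+r\langle L(p_0)\zeta,\zeta\rangle=O(\gamma^2).$$
The last two terms on the left are $O(\gamma^2)$ by (1). So, if $P_2$ is the projection onto $H_2$,
$$\|P_2(L(y)-hy-yh^*)P_2\|=O(\gamma^2)\|y\|\qquad(y\in D_2). \tag{2}$$

By functional calculus, choose nonzero positive contractions $e_1,e_2,e_3\in D_2$ with $e_1e_2=e_2$ and $e_2e_3=e_3$. Put $D_3=\overline{e_2Ae_2}$ and $D_4=\overline{e_3Ae_3}$. Choose a self-adjoint $b_1\in B$ with $\|b_1-e_1\|\le2\gamma$, and set
$$V=1+(b_1-e_1)+e_1h .$$
The element $e_1$ acts as a unit on $D_3$. Expanding to first order and using (2), we get, for contractions $y\in D_3$,
$$\begin{aligned}b_1T(y)b_1&=y+(b_1-e_1)y+y(b_1-e_1)+e_1hy+yh^*e_1+O(\gamma^2)\\&=VyV^*+O(\gamma^2).\end{aligned}\tag{3}$$
The left side belongs to $B$.

**Step 3: globalization.** Since $A$ is simple and unital, there are $a_2,\dots,a_n\in A$ with $\sum a_je_2^2a_j^*=1$. The row
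$$R=\big(e_2,\ (1-e_2^2)^{1/2}a_2e_2,\ \dots,\ (1-e_2^2)^{1/2}a_ne_2\big)$$
satisfies $RR^*=1$ and $R^*AR\subset M_n(D_3)$. Also $R^*yR=\operatorname{diag}(y,0,\dots,0)$ for $y\in D_4$.

Lemma 4.2, applied to $A\subset_\gamma B$, gives a row $R'$ over $B$ with $\|R'-R\|=O(\gamma)$. Put $W=R'VR^*$, so that $\|W-1\|=O(\gamma)$. For $x\in A$ we have $WxW^*=R'V(R^*xR)V^*R'^*$. By (3) and Lemma 4.2,
$$\operatorname{dist}(WxW^*,B)=O(\gamma^2)\|x\|. \tag{4}$$
These constants do not depend on $n$.

Taking $x=1$, choose a self-adjoint $d\in B$ with $\|d-WW^*\|=O(\gamma^2)$. The unitary $u=(WW^*)^{-1/2}W$ satisfies $\|u-1\|=O(\gamma)$ and $\|u-d^{-1/2}W\|=O(\gamma^2)$. By (4), $uAu^*\subset_\alpha B$ with $\alpha=O(\gamma^2)$. If $R'_1$ is the first entry of $R'$, then (3) shows that
$$uyu^*\longmapsto d^{-1/2}R'_1\,b_1T(y)b_1\,R_1'^*d^{-1/2}\qquad(y\in D_4)$$
is a \*-preserving linear map $uD_4u^*\to B$ within $O(\gamma^2)$ of the identity.

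Finally, let $\beta$ be the least constant with $B\subset_\beta uAu^*$. We know that $\beta=O(\gamma)$. Approximate a contraction $b\in B$ by $a\in uAu^*$, and then $a$ by $b'\in B$. The inequality $\operatorname{dist}(b,uAu^*)\le\|a-b'\|+\beta\|b-b'\|$ yields
$$\beta\le\beta^2+\alpha(1+\beta)^2=O(\gamma^2).\qquad∎$$

**Corollary 4.4.** If $(A,B)$ has $P(\gamma)$ with γ below a universal constant, then $uAu^*=B$ for a unitary $u$ with $\|u-1\|=O(\gamma)$.

*Proof.* For small γ, Proposition 4.3 improves $P(\gamma)$ to $P(\gamma/2)$. Iterating gives unitaries $u_j$ with $\|u_j-1\|=O(2^{-j}\gamma)$. The products $u_j\cdots u_0$ converge in norm to the required unitary. ∎

*Proof of Theorem A.* Apply Lemma 2.1, and apply Proposition 2.2 to one irreducible representation $\pi$ of $B$. The map $\theta=\theta_\pi$ is isometric because $A$ is simple. Since $S(A)=B$ and $\pi S$ is close to $\theta$, the representation $\pi$ is faithful.

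The bijection $\theta(x)\mapsto\pi S(x)$ from $\theta(A)$ to $\pi(B)$ is within $O(\delta)$ of the identity. So is the \*-preserving map $\theta(x)\mapsto\frac12\pi(S(x)+S(x^*)^*)$. If $\dim H=\infty$, Corollary 4.4 gives $u\theta(A)u^*=\pi(B)$ with $\|u-1\|=O(\delta)$. If $\dim H<\infty$, both algebras equal $B(H)$ and we take $u=1$.

Then $U(x)=w\,\pi^{-1}(u\theta(x)u^*)$ is a surjective isometry with $\|T-U\|=O(\delta)$, and $w^*U$ is a \*-isomorphism or a \*-anti-isomorphism. ∎

## 5. Proof of Theorem C

We use the Pytlik–Szwarc representations [PS]. Their uniform continuity was exploited in [BOT], and they were combined with Fell absorption in [O3]. Here we use them to define extensions whose isomorphism class remembers the deformation.

**Lemma 5.1** [PS]. A countable free group $F$ has unitary representations $\pi_t$ on $\ell^2F$, $0\le t\le3/4$, with cyclic vector $\delta_e$, such that
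$$\pi_0=\lambda,\qquad\langle\pi_t(g)\delta_e,\delta_e\rangle=t^{|g|},\qquad\sup_g\|\pi_s(g)-\pi_t(g)\|=O(|s-t|).$$

*Proof.* Work first on finitely supported functions. Let $P$ move each basis vector one step towards $e$ in the Cayley tree, with $P\delta_e=0$. Let $\Delta_t$ be diagonal, with entry $1$ at $e$ and $\sqrt{1-t^2}$ elsewhere. The bijection $X_t=\Delta_t(1-tP)^{-1}$ satisfies $\langle X_t\delta_x,X_t\delta_y\rangle=t^{|x^{-1}y|}$. So $\pi_t(g)=X_t\lambda_gX_t^{-1}$ extends to a unitary representation with the stated cyclic vector and coefficient. With $P_g=\lambda_gP\lambda_g^{-1}$,
$$\pi_t(g)=\Delta_t\Big(1+\sum_{j\ge0}t^{j+1}P^j(P-P_g)\Big)\lambda_g\Delta_t^{-1}.$$
The operator $P-P_g$ kills the basis vectors off the geodesic $[e,g]$. Both $P$ and $P_g$ restrict to contractions of $\ell^2[e,g]$. Hence $\|P^j(P-P_g)\|\le2$, which gives the uniform estimate. ∎

### The construction

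Let $\Gamma\supset F$ be a countable exact group. Realize all the representations $\kappa_t=\operatorname{Ind}_F^\Gamma\pi_t$ on $\ell^2(\Gamma/F)\otimes\ell^2F$, using one transversal. They satisfy the same uniform estimate. They have a cyclic vector $\xi$ whose coefficient $\varphi_t$ equals $t^{|g|}$ on $F$ and $0$ elsewhere.

Put $H=\ell^2\mathbb N\otimes\ell^2(\Gamma/F)\otimes\ell^2F$ and $\xi_n=\delta_n\otimes\xi$. For a nonempty countable set $Z\subset[0,3/4]$, let
$$K_Z=\bigoplus_{t\in Z}H\otimes\ell^2\Gamma,\qquad u_g=\bigoplus_{t\in Z}(1\otimes\kappa_t(g))\otimes\lambda_g .$$
Let $J_t=\mathcal K(H)\otimes C^*_r\Gamma$ act on the $t$-th summand. Let $J_Z$ be the $c_0$-sum of the $J_t$, and put $E_Z=C^*(J_Z,u_\Gamma)$.

The unitary $W_t(\zeta\otimes\delta_g)=(1\otimes\kappa_t(g))\zeta\otimes\delta_g$ implements Fell absorption. Thus
$$\tau_Z(a)=\bigoplus_{t\in Z} W_t(1\otimes a)W_t^*$$
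is a representation of $C^*_r\Gamma$ with $\tau_Z(\lambda_g)=u_g$. Compressing to distant coordinates of $\ell^2\mathbb N$ shows that $\|j+\tau_Z(a)\|\ge\|a\|$ for $j\in J_Z$. We therefore have an extension
$$0\to J_Z\to E_Z\xrightarrow{\ q\ }C^*_r\Gamma\to0,$$
split by $\tau_Z$.

The algebra $E_Z$ is separable and unital. It is exact, being a split extension of exact algebras (see [BO]). For infinite Γ it contains no nonzero compact operator, because it commutes with the right translations $1\otimes\rho_g$, which tend weakly to zero.

Suppose a bijection $Z\to Z'$ moves each point by at most ε. Use it to identify $K_Z$ with $K_{Z'}$ and $J_Z$ with $J_{Z'}$. Since $\|W_s-W_t\|=O(|s-t|)$, the map $T(x)=x+(\tau_{Z'}-\tau_Z)(q(x))$ is a unital \*-preserving bijection $E_Z\to E_{Z'}$ with
$$\|T-\mathrm{id}\|_{cb}=O(\varepsilon),\qquad \|T^{-1}-\mathrm{id}\|_{cb}=O(\varepsilon). \tag{5}$$

*Proof of Theorem C.* Let $\Gamma=F$ be free on generators $g_1,g_2,\dots$, and put $E_t=E_{\{t\}}$. Part 1 is (5). By Powers' theorem $C^*_rF$ is simple. So $J_t$ is a simple essential ideal with simple quotient, and is the only nontrivial ideal. In particular $E_t$ is prime. By the theorems of Kadison and Herstein, it remains to exclude \*-isomorphisms and \*-anti-isomorphisms.

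Both preserve the following property of an algebra $E$ with a unique nontrivial ideal $J$:

> (F) There are a \*-homomorphic section $\sigma:E/J\to E$ and an approximate unit of projections $(p_i)$ in $J$ such that each map $a\mapsto p_i\sigma(a)p_i$ has finite rank.

The algebra $E_0$ has (F). Take $\sigma=\tau_{\{0\}}$, and let the $p_i$ be finite-rank coordinate projections of $H$ tensored with $1$. Since $\pi_0=\lambda$, we have $p_iu_gp_i=0$ for all but finitely many $g$.

Suppose $E_t$ has (F). Let $\Psi_n:E_t\to C^*_rF$ be compression to $\xi_n\otimes\ell^2F$. Then $\Psi_n(u_g)=t^{|g|}\lambda_g$, and $\Psi_n\to0$ pointwise on $J_t$. Also $\Psi_n(p_ixp_i)\to\Psi_n(x)$, because the projection onto $\xi_n\otimes\ell^2F$ lies in $J_t$. With $\operatorname{tr}$ the canonical trace, define
$$\psi_{n,i}(g)=\operatorname{tr}\big(\Psi_n(p_i\sigma(\lambda_g)p_i)\lambda_g^*\big).$$
Since $\sigma(\lambda_g)-u_g\in J_t$, we have $\lim_n\lim_i\psi_{n,i}(g)=t^{|g|}$.

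The map $a\mapsto\Psi_n(p_i\sigma(a)p_i)$ is a completely positive contraction. So $\psi_{n,i}$ is positive definite, with $\psi_{n,i}(e)\le1$. The map also has finite rank. So $\psi_{n,i}$ is a finite sum of functions $f(\lambda_g)\operatorname{tr}(b\lambda_g^*)$, with $f$ a bounded functional, and hence lies in $\ell^2F$.

A square-summable positive definite function extends to a positive functional on $C^*_rF$ [Di, 13.8.6]. Since $\|\sum_{j\le m}\lambda_{g_j}\|\le2\sqrt m$ [AO], passing to the limit gives $mt\le2\sqrt m$ for every $m$. Thus $t=0$. ∎

## 6. Proof of Theorem D

Now take $\Gamma=SL_3(\mathbb Z)$, a free subgroup $F$ of rank two, and $I=(2/3,3/4)$. The group Γ is exact, has infinite nontrivial conjugacy classes, and has property (T).

### 6.1. Making the algebras simple

Let $E\subset B(K)$ be a separable unital C\*-algebra on a separable Hilbert space, containing no nonzero compact operator. Let $\mathcal O(E)$ be the Toeplitz–Pimsner algebra of the correspondence $K\otimes E$. It is universally generated by a unital copy of $E$ and elements $s_\alpha$, linear in $\alpha\in K$, subject to
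$$s_\beta^*s_\alpha=\langle\alpha,\beta\rangle1,\qquad xs_\alpha=s_{x\alpha}\quad(x\in E).$$
It coincides with the Cuntz–Pimsner algebra, which Kumjian [Ku] proved to be simple and purely infinite. It is exact when $E$ is exact [DS].

Write $s_1,s_2,\dots$ for the generators corresponding to an orthonormal basis of $K$. The elements $s_\mu xs_\nu^*$, for finite words $\mu,\nu$ and $x\in E$, span a dense subspace. The vacuum conditional expectation $\Theta:\mathcal O(E)\to E$ kills these elements unless both words are empty.

Fix a separable infinite-dimensional Hilbert space $\mathcal H$ and an identification $\mathcal H=K\otimes\mathcal H$. Represent $\mathcal O(E)$ by $x\mapsto x\otimes1$ and $s_\alpha\zeta=\alpha\otimes\zeta$. This representation is faithful by simplicity.

**Lemma 6.1.** Let $E,E'\subset B(K)$ be as above, and let $T:E\to E'$ be unital and linear with $\|T-\mathrm{id}\|_{cb}\le\varepsilon$. Then $\mathcal O(E)\subset_\varepsilon\mathcal O(E')$.

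*Proof.* It suffices to treat a finite sum $X=\sum s_\mu x_{\mu\nu}s_\nu^*$. Suppose all letters are at most $d$, and put $f=1-\sum_{i\le d}s_is_i^*$.

For $x\in E$, the element $x-fxf$ is a finite-rank operator on $K$ tensored with $1$. It therefore belongs to the common subalgebra $\mathcal O_\infty=C^*(s_1,s_2,\dots)$. The row $R=(s_\mu f)_\mu$ satisfies $R^*R=\operatorname{diag}(f,\dots,f)$, and
$$X=X_0+R[x_{\mu\nu}]R^*\qquad\text{with }X_0\in\mathcal O_\infty .$$
Put $X'=X_0+R[T(x_{\mu\nu})]R^*\in\mathcal O(E')$.

Apply Θ entrywise to $R^*XR$. Since $\Theta(fxf)=x$ and $\Theta(\mathcal O_\infty)=\mathbb C1$, the result is $[x_{\mu\nu}]$ plus a scalar matrix. Its norm is at most $\|X\|$. As $T-\mathrm{id}$ kills scalars,
$$\|X'-X\|\le\big\|[(T-\mathrm{id})(x_{\mu\nu})]\big\|\le\varepsilon\|X\|.\qquad∎$$

### 6.2. A countable invariant

The following use of property (T) and separability is in the spirit of [Oz].

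For a separable unital C\*-algebra $A$, put $Q=A\otimes_{\max}C^*_r\Gamma$. A unital representation of $Q$ is a commuting pair $\Sigma=(\sigma,w)$, where $\sigma$ represents $A$ and $w$ is a *tempered* representation of Γ, meaning one weakly contained in λ. By Fell absorption, $\Sigma\otimes\kappa_s:=(\sigma\otimes1,w\otimes\kappa_s)$ is another such pair.

For projections $p,p'\in Q$, let $c(p,p')$ be the supremum of those $s\in I$ for which there are representations $\Sigma,\Sigma'$ of $Q$ satisfying
$$\Sigma(p)\ne0,\qquad\operatorname{ran}\Sigma'(p')\text{ is cyclic for }\Sigma',\qquad\Sigma\otimes\kappa_s\prec\Sigma'. \tag{6}$$
Here $\prec$ denotes weak containment, and $\sup\emptyset=0$.

This number depends only on the unitary equivalence classes of $p$ and $p'$. There are countably many such classes, since $Q$ is separable. So the set $\Lambda(A)$ of all the numbers $c(p,p')$ is countable, and it is an isomorphism invariant of $A$.

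**Proposition 6.2.** Let $Z\subset I$ be nonempty and countable, and let $A$ be $E_Z$ or $\mathcal O(E_Z)$. Then $Z\subset\Lambda(A)$.

*Proof.* If $A=E_Z$, put $\Theta=\mathrm{id}$. Fix $t\in Z$. Let $e_{n1}=\langle\cdot,\xi_1\rangle\xi_n\in\mathcal K(H)$, and put $v_g=e_{11}\otimes\lambda_g\in J_t$.

By property (T), $C^*(\Gamma)$ contains the Kazhdan projection, which acts in every representation as the projection onto the invariant vectors. Let $p,p'\in Q$ be its images under the homomorphisms defined by $g\mapsto u_g\otimes\lambda_g$ and $g\mapsto v_g\otimes\lambda_g$, respectively. We show that $c(p,p')=t$.

**Lower bound.** Define states of $Q$ by
$$\omega(x\otimes\lambda_g)=\langle q(\Theta x)\rho_g\delta_e,\delta_e\rangle,$$
$$\omega_n(x\otimes\lambda_g)=\langle\Theta(x)(1\otimes\rho_g)(\xi_n\otimes\delta_e),\xi_n\otimes\delta_e\rangle,$$
where the second formula uses the $t$-th summand of $K_Z$. Let $\Sigma=(\sigma,w)$ be the GNS representation of ω, with cyclic vector Ω. Let $\Sigma'$ be that of $\omega_1$. Since $\omega(u_g\otimes\lambda_g)=1=\omega_1(v_g\otimes\lambda_g)$, the first two conditions in (6) hold.

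Each $\omega_n$ is a vector state of $\Sigma'$, since it is obtained from $\omega_1$ by conjugating with $e_{n1}\otimes1\in J_t$. Checking separately the cases $\Theta(x)\in J_Z$ and $\Theta(x)=u_h$, we find
$$\lim_n\omega_n(x\otimes\lambda_g)=\varphi_t(g)\,\omega(x\otimes\lambda_g).$$
The limit is the vector state of $\Sigma\otimes\kappa_t$ at $\Omega\otimes\xi$.

This vector is cyclic. Indeed, $w_g\Omega=\sigma(u_g^*)\Omega$, so $\sigma(A)\Omega$ is dense, and $xu_g\otimes\lambda_g$ sends $\Omega\otimes\xi$ to $\sigma(x)\Omega\otimes\kappa_t(g)\xi$. Hence $\Sigma\otimes\kappa_t\prec\Sigma'$, and $c(p,p')\ge t$.

**Upper bound.** Suppose (6) holds, with $\Sigma'=(\sigma',w')$ acting on $H'$. Put $U_g=\sigma'(u_g)w'_g$. Since $\Sigma(p)\ne0$, the representation $g\mapsto\Sigma(u_g\otimes\lambda_g)$ has a nonzero invariant vector. So (6) implies $\kappa_s\prec U$.

Let $M$ be the closed span of the ranges of the $\sigma'(s_\alpha)$, with $M=0$ if $A=E_Z$. It reduces $\sigma'(E_Z)$ and $w'$. When $A=\mathcal O(E_Z)$, the unitary $\alpha\otimes\zeta\mapsto\sigma'(s_\alpha)\zeta$ identifies $K_Z\otimes H'$ with $M$. Under this identification $E_Z$ acts on the first factor and $w'$ acts on the second. So $U|_M\cong u\otimes w'$ is tempered. Likewise $v\otimes w'$ is tempered on its support, and has no invariant vector because Γ is nonamenable. Hence $\operatorname{ran}\Sigma'(p')\subset M^\perp$.

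Every $\sigma'(s_\alpha)^*$ kills $M^\perp$. By cyclicity and the density of the span of the $s_\mu xs_\nu^*$, the space $M^\perp$ is therefore spanned by the vectors
$$\sigma'(x)w'_g\zeta=\sigma'(xv_e)w'_g\zeta\qquad(x\in E_Z,\ g\in\Gamma,\ \zeta\in\operatorname{ran}\Sigma'(p')).$$
Thus $J_t=\mathcal K(H)\otimes C^*_r\Gamma$ acts nondegenerately on $M^\perp$. We may write $M^\perp=H\otimes H''$, with $J_t$ acting as $\mathrm{id}\otimes\sigma''$ and $w'$ acting as $1\otimes w''$. Then
$$U_g|_{M^\perp}=(1\otimes\kappa_t(g))\otimes\sigma''(\lambda_g)w''_g .$$

Let $r>\log3/\log(1/t)$. Then $r>2$ and $\varphi_t\in\ell^r\Gamma$. Call a representation an *$\ell^r$-representation* if its coefficients lie in $\ell^r$ for a dense subspace of vectors. The representation $\kappa_t$ has this property, as does λ. The property passes to direct sums, to tensor products with arbitrary representations, and to restrictions to subgroups.

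So $U|_F$, and with it $\pi_s$, is weakly contained in an $\ell^r$-representation of $F$. Okayasu [Ok, Corollary 3.5] proved that $s^{|g|}$ extends to a state on the $\ell^r$-completion of $\mathbb C[\mathbb F_2]$ if and only if $s\le3^{-1/r}$. Letting $r$ decrease to $\log3/\log(1/t)$ gives $s\le t$. ∎

### 6.3. Conclusion

For $a\in I$, put $Z_a=(a+\mathbb Q)\cap I$. The use of dense parameter sets follows [RR]. Partition $I$ into finitely many short intervals, each of which meets every $Z_a$ in a countably infinite set. This shows that any two sets $Z_a,Z_b$ admit bijections moving points arbitrarily little.

By (5), $d_{cb}(E_{Z_a},E_{Z_b})=1$. By Lemma 6.1, applied to $T$ and $T^{-1}$, the algebras $\mathcal O(E_{Z_a})$ and $\mathcal O(E_{Z_b})$ have arbitrarily close faithful unital representations.

Within each of these two families, isometric algebras are isomorphic or anti-isomorphic. For the simple algebras this follows from the theorems of Kadison and Herstein. For a Jordan \*-isomorphism onto $E_Z$, compose with the restrictions $E_Z\to E_{\{t\}}$, which separate points. Each $E_{\{t\}}$ generates a factor and so is prime. Each composite is therefore multiplicative or antimultiplicative. The alternative is the same for all $t$, because all the composites induce the same map onto the noncommutative quotient $C^*_r\Gamma$.

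Thus the countable set $\Lambda(A)\cup\Lambda(A^{op})$ is constant on isometry classes in each family. By Proposition 6.2 it contains the parameter $a$. Each isometry class therefore contains only countably many parameters, and each family has continuum many classes. ∎
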